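# Completeness of Products of Solutions and the Linearized Calderón Problem on Smooth Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(M,g)$ be any smooth compact connected Riemannian manifold of dimension $n\ge2$ with boundary. Let $P_1,P_2$ be perturbations of $-\Delta_g$ by complex lower-order terms, Lipschitz in first order and bounded in zeroth order. We prove that products of solutions of $P_1u_1=0$ and $P_2u_2=0$, with boundary values supported in an arbitrary open patch, span a dense subspace of $L^2(M)$. No analyticity, self-adjointness or spectral condition is needed. We also prove that local Cauchy data determine the lower-order terms up to gauge, and we solve the linearized anisotropic Calderón problem at every smooth metric for $n\geq 3$. The main estimate is a multiplier inequality for $\Delta_x-\Delta_y$ in negatively curved conformal metrics.

## 1 Introduction

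Calderón [Ca] reduced the linearized inverse conductivity problem to a completeness property of harmonic functions. Completeness of products of solutions of one equation is equivalent to injectivity of the linearized Dirichlet-to-Neumann map. Completeness for two different equations gives uniqueness in the nonlinear problem, as in [SU]. The known proofs of completeness construct special solutions, and for this they need analyticity or a particular geometry. Here we prove completeness on an arbitrary smooth manifold.

Let $(M,g)$ be a smooth compact connected Riemannian manifold of dimension $n\ge2$ with smooth boundary, and let $\Sigma\subset\partial M$ be non-empty and open. We call an operator *admissible* if it has the form
$$P=-\Delta_g+b+V,$$
where $\Delta_g=\operatorname{div}\nabla$, $b$ is a complex Lipschitz vector field, and $V\in L^\infty(M;\mathbb C)$. Put
$$\mathcal S(P)=\{u\in H^2(M)\cap C^1(M):\ Pu=0,\ \operatorname{supp}u|_{\partial M}\subset\Sigma\}.$$
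If $P$ has smooth coefficients, we keep only the $u\in C^\infty(M)$.

**Theorem 1.1.** *Let $P_1,P_2$ be admissible and $q\in L^2(M)$. If*
$$\int_M q\,u_1u_2\,dV_g=0\qquad\text{for all }u_1\in\mathcal S(P_1),\ u_2\in\mathcal S(P_2),$$
*then $q=0$. If $P_1,P_2$ have smooth coefficients, the same holds for every compactly supported distribution $q$ in $M^{\mathrm{int}}$.*

Thus the products span a dense subspace of $L^2(M)$, and of $C^\infty(M^{\mathrm{int}})$ when the coefficients are smooth.

The closest earlier result is the main theorem of Busch, Liimatainen and Uhlmann [BLU]. It treats $q\in L^\infty$ and $P_2=\overline{P_1}$. It assumes that $P_1$ is formally self-adjoint without Dirichlet eigenvalue $0$, and that the metric, the coefficients and the patch are real-analytic. Theorem 1.1 removes all of these hypotheses. The result of [BLU] builds on the Euclidean theorems of [DKSU, SjU]. With full data, completeness was also known on certain Kähler manifolds [GST] and transversally anisotropic manifolds [DKLS, KLS].

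One cannot in general prescribe $u_1$ and $u_2$ on disjoint sets. On a product $[0,1]_t\times M_0$ with $M_0$ closed, separation of variables shows that $q=t-\frac12$ annihilates $u_1u_2$ whenever the $u_j$ are harmonic, $u_1|_{t=1}=0$ and $u_2|_{t=0}=0$. Compare [DKN].

The nonlinear problem has recently been studied on general smooth manifolds of dimension $n\ge3$. OpenAI announced that data on one patch determine a smooth metric [OA1], and also a smooth unitary connection of rank two [OA2]. Chen, Jiang, Liu and Tao [CJLT] showed that the full Dirichlet-to-Neumann map determines a smooth real potential. As noted in [BLU], nonlinear uniqueness is not known to imply injectivity of the linearization. Our argument gives both. Define
$$\mathcal C(P)=\{(u|_{\partial M},\partial_\nu u|_\Sigma):\ u\in H^2(M),\ Pu=0,\ \operatorname{supp}u|_{\partial M}\subset\Sigma\}.$$

**Theorem 1.2.** *Let $P_j=-\Delta_g+b_j+V_j$ be admissible. Then $\mathcal C(P_1)=\mathcal C(P_2)$ if and only if $P_2=cP_1c^{-1}$ for a nowhere vanishing $c\in C^{1,1}(M)$ with $c=1$ and $\partial_\nu c=0$ on $\Sigma$. In particular, if $b_1=b_2$ and $\mathcal C(P_1)=\mathcal C(P_2)$, then $V_1=V_2$.*

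This extends [CJLT] to local data, bounded complex potentials and first-order terms. To our knowledge the statement for bounded potentials is new even for Euclidean domains with $n\ge3$. See [Is, UW] for results under geometric conditions, and [IUY, GT] for $n=2$.

Finally, consider a variation $\dot g$ of the metric. The corresponding derivative of the Dirichlet energy form is $-\int_M\gamma(\nabla u_1,\nabla u_2)\,dV_g$, where $\gamma=\dot g-\frac12(\operatorname{tr}\dot g)g$.

**Theorem 1.3.** *Let $n\ge3$ and let $\dot g$ be a smooth symmetric $2$-tensor. Then $\int_M\gamma(\nabla u_1,\nabla u_2)\,dV_g=0$ for all $u_1,u_2\in\mathcal S(-\Delta_g)$ if and only if $\dot g=\mathcal L_Zg$ for a smooth vector field $Z$ that is tangent to $\partial M$ and vanishes on $\Sigma$.*

For earlier work on this question with full data see [Sh], and [MS] for conformally Euclidean metrics. All three theorems follow from Theorem 4.1, which treats perturbations of any order.

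### Sketch of the proof of Theorem 1.1

The hypothesis gives a linear map $u\mapsto w$ from solutions of $P_1u=0$ to solutions of $P_2^tw=qu$ that vanish on a fixed open set. Its kernel $K(x,y)$ solves one elliptic equation in $x$ and another in $y$. We continue $K$ up to the diagonal and bound its singularity there. The bound forces $w=au$ for a function $a$. A first-order equation then gives $a=0$, and so $q=0$.

The plan of continuing a kernel from a cross and taking its flux through shrinking spheres is that of [OA1], also followed in [CJLT]. Those papers continue the kernel by expansions in common bases, as in [Ze], and estimate it using spherical harmonics. We use no result from them, and we carry out both steps differently:

- The continuation uses a Hartogs-type lemma, proved in the spirit of Ehrenpreis [Eh], and a maximum principle for distances in negatively curved conformal metrics.
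- The bound comes from a Morawetz multiplier [Mo] for $\Delta_x-\Delta_y$. As in the Pestov identity [PSU], negative curvature supplies the sign. The weight may vanish near the diagonal, so no prior control of the singularity is needed. The gain is large enough to absorb rough lower-order terms.

### Outline of the paper

Section 2 states the main local result, Theorem 2.1, and constructs the kernel. Section 3 proves the estimate and Theorem 2.1. Section 4 contains the global argument and the proofs of Theorems 1.1–1.3. Appendix A treats Green's operators and jets of solutions.

### 1.1 Notation and definitions

Integrals use Riemannian volume, and $L^t$ is the transpose for the bilinear pairing. Transposes of admissible operators are admissible. We write $d=d_g(x,y)$.

We use standard $L^p$ elliptic regularity [GiT, Ch. 9]. We also use unique continuation: an $H^2_{\rm loc}$ solution of an admissible equation on a connected open set is zero if it vanishes on a non-empty open subset [H2, Thm. 17.2.6].

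Let $X$ be a bounded coordinate domain. A smooth real function $\phi$ is a *Carleman weight* on $\overline X$ if $d\phi\ne0$ and
$$\nabla^2\phi(e,e)+\nabla^2\phi(e',e')>0$$
on $\overline X$, for $e=\nabla\phi/|\nabla\phi|$ and all unit vectors $e'\perp e$. This condition is conformally invariant. If $d\psi\neq0$ on $\overline X$, it holds for $e^{\mu\psi}$ with $\mu$ large. For a Carleman weight and an admissible $L$, Hörmander's estimate [H1, Thm. 8.3.1] gives, after absorbing lower-order terms,
$$\|e^{\tau\phi}v\|_{L^2}\le C\|e^{\tau\phi}Lv\|_{L^2},\qquad v\in H^2_0(X),\ \tau\ge\tau_0.\tag{1.1}$$

From now on we fix admissible operators $P,Q$ and an integer $m\ge1$. **If $m\ge2$, we assume that $P$ has smooth coefficients.**

Take a small $\beta\in C_c^\infty(\Sigma)$ with $\beta\geq0$ and $\Sigma'=\{\beta>0\}\ne\emptyset$. Pushing $\partial M$ outwards by the distance $\beta$ gives a smooth compact manifold $\tilde M\supset M$. Extend $g,P,Q$ to $\tilde M$ with the same regularity. Let $O=\tilde M^{\rm int}\setminus M$, fix disjoint small closed balls $E,E_0\subset O$, and put $N=\tilde M^{\rm int}\setminus E_0$. The set $N$ is connected.

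Lemma A.1 provides inverses $G,G_Q:L^2(\tilde M)\to H^2\cap H^1_0(\tilde M)$ of the Dirichlet problems for $P,Q$, after these operators are modified inside $E_0$. Thus $PGf=f$ on $N$, and $GPw=w$ if $w\in H^2\cap H^1_0$ vanishes on $E_0$. The same holds for $G_Q,Q$ and for $G_Q^t,Q^t$. For $x$ in a compact subset of $N$, the kernel of $G$ satisfies
$$|\partial_y^\alpha G(y,x)|\le Cd^{\,7/4-n-m},\qquad|\alpha|\le m.\tag{1.2}$$

Let $\mathcal H=G(C_c^\infty(E^{\rm int}))$. Its elements lie in $C^m(\tilde M)$ and restrict to elements of $\mathcal S(P)$. A *frame of order $l$* at $y_0\in N\setminus E$ consists of finitely many $u_i\in\mathcal H$ and differential operators $c_i$ of order at most $l$ with the following property. For $y$ near $y_0$ and every solution of $Pu=0$ near $y$,
$$u-\sum_i(c_iu)(y)\,u_i\quad\text{has zero $l$-jet at }y.\tag{1.3}$$
Frames exist by Lemma A.2.

## 2 Local kernel constructions

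Let $R$ be a differential operator of order at most $m$ on $\tilde M$ with $L^2$ coefficients. For $u\in\mathcal H$ put $\mathcal A_Ru=G_QRu$.

**Theorem 2.1.** *Let $\Omega\subset N$ be a connected open set containing $E$. Let $y_0\in N\setminus\Omega$, and suppose that near $y_0$ the set $\Omega$ contains one side of a smooth hypersurface through $y_0$. Assume that the coefficients of $R$ vanish on $\Omega$, and that $\mathcal A_Ru=0$ on $\Omega$ for all $u\in\mathcal H$. If $(u_i,c_i)$ is a frame of order $m-1$ at $y_0$, then on a fixed neighborhood of $y_0$,*
$$\mathcal A_Ru=\sum_i(c_iu)\,\mathcal A_Ru_i\qquad\text{for all }u\in\mathcal H.$$

We assume these hypotheses throughout Sections 2 and 3. Take coordinates $z$ centered at $y_0$ in which $\Omega$ contains $\{z_n<0\}$ near $0$. Set $y'=z'/\varepsilon$ and $y_n=z_n/\varepsilon+|y'|^2$. For small $\varepsilon$ this gives a chart $U=\{|y|<6\}\Subset N\setminus E$ with
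$$U\setminus\Gamma\subset\Omega,\qquad\Gamma=\{y\in U:y_n\ge|y'|^2\}.$$
We write $\Gamma_t=\Gamma\cap\{y_n\le t\}$.

### 2.1 The kernel on a cross

We study $L^2_{\rm loc}$ solutions of the system
$$P_x^tK=0,\qquad Q_yK=R_yG(y,x).\tag{2.1}$$
The right side is zero for $y\in\Omega$ and lies in $L^2_{\rm loc}$ off the diagonal. Since $P_x^t+Q_y$ is elliptic, solutions lie in $H^2_{\rm loc}$.

We call a solution of the homogeneous system a *product solution*. Product solutions have the unique continuation property. Interior estimates, applied first in $x$ and then in $y$, show that a product solution $W$ has $\partial_x^\alpha\partial_y^{\alpha'}W\in L^2_{\rm loc}$ for $|\alpha|,|\alpha'|\le2$.

For $x\in\Omega$ define $K(x,\cdot)=G_Q\big(R\,G(\cdot,x)\big)$. This solves (2.1) on $\Omega\times N$. For $\varphi\in C_c^\infty(E^{\rm int})$ we have $\int K(x,\cdot)\varphi(x)\,dx=\mathcal A_RG\varphi$, so $K=0$ on $E^{\rm int}\times\Omega$. By unique continuation, $K=0$ on $\Omega\times\Omega$.

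We may therefore set $K=0$ on $N\times\Omega$. In particular, $K$ solves (2.1) on $(U\times U)\setminus(\Gamma\times\Gamma)$ and vanishes for $y\notin\Gamma$.

For an open set $Y\Subset U$, the function $K_Y(x,\cdot)=G_Q\big(\mathbb 1_YR\,G(\cdot,x)\big)$ solves (2.1) on $(U\setminus\overline Y)\times Y$. Subtracting it turns solutions of (2.1) on that set into product solutions.

**Lemma 2.2.** *Let $X,Y\Subset U$ be domains with Carleman weights $\phi_1,\phi_2$ on their closures, and let $\Phi=\phi_1(x)+\phi_2(y)$. Let $c<c_1$. Let $S\subset\{\Phi<c_1\}$ be relatively closed in $X\times Y$, with $S\cap\{\Phi\ge c\}$ compact. If $W$ is a product solution on $(X\times Y)\setminus S$, then there is a product solution on $\{\Phi>c\}$ that equals $W$ on $\{\Phi>c_1\}$.*

*Proof.* Write $L_1=P_x^t$ and $L_2=Q_y$. Choose $\theta\in C^\infty(X\times Y)$ vanishing near $S$, such that $\operatorname{supp}(1-\theta)$ lies in $\{\Phi<c_1\}$ and meets $\{\Phi\ge c\}$ in a compact set. Let $\chi\in C_c^\infty(X\times Y)$ equal $1$ near that compact set.

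Put $f_j=L_j(\theta W)$. Then $\chi f_j=f_j$ on $\{\Phi>c\}$. Since $L_2f_1=L_1f_2$,
$$L_2(\chi f_1)=L_1(\chi f_2)+e,\qquad e=[L_2,\chi]f_1-[L_1,\chi]f_2.$$
The function $e\in L^2$ is supported in $\{\Phi\le c\}$.

Write $\|\cdot\|_\tau=\|e^{\tau\Phi}\cdot\|_{L^2(X\times Y)}$. By (1.1) and the elliptic estimate, $L_1:H_0^2(X)\to L^2(X)$ is injective with closed range. Let $\Pi_\tau$ be the orthogonal projection onto this range in $L^2(X,e^{2\tau\phi_1})$, and let $T_\tau=L_1^{-1}\Pi_\tau$.

Both operators act only in $x$, so they commute with $L_2$. They are uniformly bounded for $\|\cdot\|_\tau$, by (1.1) in the case of $T_\tau$. Define
$$v_\tau=T_\tau(\chi f_1),\qquad r_\tau=(1-\Pi_\tau)(\chi f_1).$$
Then
$$L_1v_\tau=\chi f_1-r_\tau,\qquad L_2v_\tau=\chi f_2+T_\tau e,\qquad L_2r_\tau=(1-\Pi_\tau)e.$$

The function $r_\tau$ has compact support in $y$. Hence (1.1) in $y$ gives $\|r_\tau\|_\tau\le C\|e\|_\tau\le Ce^{c\tau}$. Next, $L_1(v_{\tau+1}-v_\tau)=r_\tau-r_{\tau+1}$, so (1.1) in $x$ gives $\|v_{\tau+1}-v_\tau\|_\tau\le Ce^{c\tau}$.

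As $\tau\to\infty$ through the integers, $v_\tau$ therefore converges in $L^2_{\rm loc}(\{\Phi>c\})$ to some $v$, while $r_\tau$ and $T_\tau e$ tend to $0$ there. Thus $L_jv=f_j$. Also $\|v_\tau\|_\tau\le Ce^{c_1\tau}$, so $v=0$ on $\{\Phi>c_1\}$. The required solution is $\theta W-v$. ∎

**Lemma 2.3.** *Let $0<\varepsilon<1$, let $X=\{|x'|<3,\ \varepsilon<x_n<4\}$, and let $X'\Subset X$ be open. For a sufficiently small ball $B$ about $0$, the system (2.1) has solutions on $X'\times B$ and on $B\times X'$ that agree with $K$ outside $\Gamma\times\Gamma$.*

*Proof.* Let $Y=\{|y'|<2\sigma,\ |y_n|<\sigma^2\}$ with $\sigma^2<\varepsilon$. Then $W=K-K_Y$ is a product solution on $X\times Y$ outside $S=(X\times Y)\cap(\Gamma\times\Gamma)$.

The function $\psi=e^{x_1}(x_n-\varepsilon)(4-x_n)$ has no critical point on $\overline X$. For large $\mu$ and any $\Lambda>0$, the functions
$$\phi_1=e^{\mu\psi}-1,\qquad\phi_2=\Lambda(e^{-\mu y_n}-1)$$
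are Carleman weights. Let $c_1=1+\max_{\overline X}\phi_1$. Take $\Lambda$ so large that $\phi_2<-c_1$ at $y_n=\sigma^2$ and $\phi_2>c_1$ at $y_n=-\sigma^2$.

We have $\Phi<c_1$ on $S$. The set $\overline S$ meets $\partial(X\times Y)$ only where $x_n\in\{\varepsilon,4\}$ or $y_n=\sigma^2$, and $\Phi\le0$ at those points. So Lemma 2.2 applies with any $c$ such that $0<c<\min_{\overline{X'}}\phi_1$. The resulting solution is defined on $X'\times B$ for small $B$.

From any point of $\{\Phi>c\}\setminus S$ we can reach $\{\Phi>c_1\}$ within that set by decreasing $y_n$. By unique continuation, the solution agrees with $W$ outside $S$. Adding $K_Y$ proves the first claim. For the second, exchange the variables and use $K-K_X$ on $Y\times X$. ∎

### 2.2 Continuation up to the diagonal

Let $e_n=(0,\dots,0,1)$ and define
$$D=\{|y-e_n|\le2\},\qquad\omega(y)=e^{\lambda|y-e_n|^2},\qquad\omega_0=\omega(0),\qquad g_k=e^{2k\omega}g.$$
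On $\Gamma_{1/2}$ we have $|y-e_n|^2\le1-y_n/2$. Hence $\omega\le\omega_0$ on $\Gamma_{1/2}$, with equality only at $0$.

**Lemma 2.4.** *One can fix $\lambda$ so that, for all large $k$, the boundary $\partial D$ is strictly convex for $g_k$ and the sectional curvatures satisfy $\sec_{g_k}\le-cke^{-2k\omega}$ on $D$.*

*Proof.* For $f=k\omega$ and a $2$-plane $\Pi$,
$$e^{2f}\sec_{g_k}(\Pi)=\sec_g(\Pi)-\operatorname{tr}_\Pi\nabla^2f-|(\nabla f)_{\Pi^\perp}|^2.$$
Put $\psi=|y-e_n|^2$. Since $k\omega\ge1$,
$$\operatorname{tr}_\Pi\nabla^2f+|(\nabla f)_{\Pi^\perp}|^2\ge k\lambda\omega\big(\operatorname{tr}_\Pi\nabla^2\psi+\lambda|\nabla\psi|^2\big).$$
Near $e_n$ we have $\nabla^2\psi>0$, and elsewhere $\nabla\psi\ne0$. So the bracket is bounded below by a positive constant for large $\lambda$.

The second fundamental form of $\partial D$ for $g_k$ is $e^f(\mathrm{II}_g+(\partial_\nu f)g)$, which is positive for large $k$. ∎

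By the Cartan–Hadamard theorem [BH, Thm. II.4.1], any two points of $(D,g_k)$ are joined by a unique geodesic. The distance $\rho_k(x,y)$ is smooth off the diagonal.

For a tangent vector $\Xi$ at $(x,y)$, let $\Xi^\perp$ be the pair of its components orthogonal to that geodesic. Let $J$ be the Jacobi field with these end values. The second variation formula gives, in the metric $g_k\oplus g_k$,
$$\nabla^2\rho_k(\Xi,\Xi)=\int_0^{\rho_k}\big(|J'|^2-\sec\cdot|J|^2\big),\tag{2.2}$$
where the curvature is that of the plane spanned by $J$ and the geodesic. This is positive when $\Xi^\perp\ne0$.

**Proposition 2.5.** *There are an open neighborhood $B_1\subset\{|y|<1/4\}$ of $0$ and $\sigma_0\in(0,\omega_0)$ with the following properties. The set $\Gamma\cap B_1\cap\{\omega\ge\sigma_0\}$ is compact. The system (2.1) has a solution on $\{(x,y)\in D^{\rm int}\times B_1:x\ne y\}$ that vanishes for $y\notin\Gamma$.*

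*Proof.* **Step 1: the initial region.** By Lemma 2.3, $K$ extends to $(D^{\rm int}\setminus\Gamma_{1/2})\times B$ for a ball $B\subset\{|y|<1/4\}$ about $0$. Fix $\delta>0$ with $\Gamma_\delta\subset B$, and put $T=\Gamma\cap\{y_n=\delta\}$.

The second part of Lemma 2.3 extends $K$ to $B'\times T'$, where $B'\subset B$ is a ball about $0$ and $T'\subset B$ is a neighborhood of $T$. On their overlap $(B'\setminus\Gamma)\times T'$, both extensions equal the original $K$.

So for $y\in T'$ the kernel is defined for all $x\in D^{\rm int}$ outside $\Gamma_{1/2}\setminus B'$. On the compact set $(\Gamma_{1/2}\setminus B')\cup T$ we have $\omega\le\omega_*$ for some $\omega_*<\omega_0$.

**Step 2: a radius function.** The sublevel sets of $\omega$ are coordinate balls. So the $g_k$-diameter of $\{\omega\le a\}$ is at most $C_0e^{ka}$, with $C_0$ independent of $k$ and $a$. Take $k$ so large that all closed $g_k$-balls with center in $B$ and radius $2C_0e^{k\omega_0}$ lie in $\{|x-e_n|<3/2\}$. This is possible because $B\subset\{|y-e_n|<5/4\}$.

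For $y\in B$, let $r_k(y)$ be the infimum of the $r\in(0,2C_0e^{k\omega_0})$ with this property: for some neighborhood $Y\subset B$ of $y$, the system (2.1) has a solution on
$$\{(x,z)\in D^{\rm int}\times Y:\ \rho_k(x,z)>r\}$$
that equals $K$ where $|x-e_n|>3/2$. Any two such solutions agree on their common domain. To see this, move $x$ away from $z$ along a geodesic and use unique continuation.

The function $r_k$ is upper semicontinuous and vanishes outside $\Gamma$. By Step 1,
$$r_k\le C_0e^{k\omega_0}\ \text{ on }B,\qquad r_k\le C_0e^{k\omega_*}\ \text{ on }T.$$

**Step 3: $r_k$ has no positive local maximum.** Suppose that it has one at $y_1$, with value $r$. Then $K$ is defined on $\{\rho_k>r\}$ for $y$ near $y_1$.

Let $\rho_k(x_1,y_1)=r$. Take $g_k$-normal coordinates $\xi$ at $x_1$ and $\eta$ at $y_1$ such that $d\rho_k=d\xi_n+d\eta_n$ at $(x_1,y_1)$. By (2.2), for some $a>0$,
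$$\rho_k-r\ge\xi_n+\eta_n+5a(|\xi'|^2+|\eta'|^2)-C|(\xi,\eta)|^3.$$
For small $\varepsilon$, the functions
$$\phi_1=\xi_n+3a|\xi'|^2-2a\xi_n^2,\qquad\phi_2=\eta_n+3a|\eta'|^2-2a\eta_n^2$$
are Carleman weights on the closures of $X=\{|\xi|<\varepsilon\}$ and $Y=\{|\eta|<\varepsilon\}$. On $S=\{\rho_k\le r\}\cap(X\times Y)$ they satisfy $\Phi\le-a|(\xi,\eta)|^2$.

Apply Lemma 2.2 to $K-K_Y$ with $c=-a\varepsilon^2/2$ and $c_1=\varepsilon/4$. This gives a solution of (2.1) near $(x_1,y_1)$. It agrees with $K$ at nearby points where $\rho_k>r$. Indeed, increasing $\xi_n$ to $\varepsilon/2$ increases both $\rho_k$ and $\Phi$, and leads into $\{\Phi>c_1\}$.

Do this for every $x_1$ on the sphere. Restrict the solutions to boxes in the coordinates $(\rho_k,\text{angle},y)$ given by polar coordinates about $y$. Every component of an intersection of two boxes meets $\{\rho_k>r\}$, so the solutions patch together. Finitely many boxes cover the sphere. Hence $r_k(y_1)<r$, a contradiction.

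**Step 4: conclusion.** The function $r_k$ attains its maximum over $\Gamma_\delta$. By Step 3, this maximum is zero or is attained on $T$. Thus $r_k\le C_0e^{k\omega_*}$ on $\Gamma_\delta$.

Choose $\omega_*<\omega'<\sigma_0<\omega_0$ and put $B_1=B\cap\{y_n<\delta,\ \omega>\omega'\}$. Then $\Gamma\cap B_1\cap\{\omega\ge\sigma_0\}=\Gamma_\delta\cap\{\omega\ge\sigma_0\}$, which is compact.

As $k\to\infty$, the $g_k$-balls of radius $2C_0e^{k\omega_*}$ centered in $B_1$ shrink uniformly to their centers. For every small $\varepsilon$ we therefore obtain a solution on $\{d>\varepsilon\}\cap(D^{\rm int}\times B_1)$. All of these equal $K$ for $|x-e_n|>3/2$. By unique continuation they are compatible, and they vanish for $y\notin\Gamma$. ∎

From now on, $K$ denotes the solution given by Proposition 2.5.

## 3 Local injectivity

### 3.1 A weighted estimate

**Proposition 3.1.** *Let $s>\max(1,n-2)$. There are $C,k_0$ such that*
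$$k\int_{\{\rho_k>t\}}\rho_k^s\big(|\nabla v|^2+d^{-2}|v|^2\big)\le C\int_{\{\rho_k>t\}}\rho_k^s\big(|P_x^tv|^2+|Q_yv|^2\big)\tag{3.1}$$
*for all $k\ge k_0$, all $t>0$, and all $v\in H^2$ with compact support in $\{|y-e_n|<3/2,\ 0<d<k^{-3}\}$. The gradient and the volume are those of $g\oplus g$.*

*Proof.* Write $\rho=\rho_k$ and $\kappa=ke^{-2k\omega(y)}$. In the region considered, $e^{k\omega(x)}$ and $e^{k\omega(y)}$ are comparable. For large $k$ we have
$$\tfrac12e^{k\omega(y)}d\le\rho\le2e^{k\omega(y)}d,\qquad\kappa\rho^2\le1.\tag{3.2}$$
In Steps 1–3, all derivatives, norms and volumes refer to $g_k\oplus g_k$, and $v$ is real.

**Step 1: geometry.** We claim that
$$\nabla^2\rho(\Xi,\Xi)\ge c\kappa\rho|\Xi^\perp|^2,\qquad|\Delta_x\rho-\Delta_y\rho|\le Ck^{-1}\kappa\rho,\qquad\rho\Delta_x\rho=n-1+O(k^{-4}).\tag{3.3}$$

The first bound follows from (2.2), Lemma 2.4, $\kappa\rho^2\le1$, and the elementary inequality
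$$|J(0)|^2+|J(\rho)|^2\le4\int_0^\rho\big(\rho^{-1}|J|^2+\rho|J'|^2\big).$$

For the other two, rescale to the metric $\hat g=k^2e^{-2k\omega(y)}g_k$, with $y$ fixed. In the coordinates $k(\,\cdot-y)$ it is uniformly elliptic and bounded in $C^\infty$ on the unit ball. Its distance is $\hat\rho=ke^{-k\omega(y)}\rho\le2k^{-2}$.

Let $\varsigma$ be the unit tangent of the geodesic at $y$. The expansion of volume in normal coordinates shows that $\hat\Delta_x\hat\rho$ and $\hat\Delta_y\hat\rho$ are both equal to
$$\frac{n-1}{\hat\rho}-\frac{\hat\rho}3\widehat{\operatorname{Ric}}(\varsigma,\varsigma)+O(\hat\rho^2).$$
Scaling back gives the last bound in (3.3). It also gives $|\Delta_x\rho-\Delta_y\rho|\le Cke^{-k\omega(y)}\hat\rho^2=Ck\hat\rho\,\kappa\rho$, which implies the second.

**Step 2: angular derivatives.** Let $w=\rho^s\vartheta(\rho)$, where $\vartheta\ge0$ is smooth, nondecreasing and zero near $0$. Put
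$$\Box=\Delta_x-\Delta_y,\qquad\Xi=(\nabla_xv,-\nabla_yv).$$
For every smooth function $\phi$, integration by parts gives
$$\int\nabla^2\phi(\Xi,\Xi)=-\int\Box v\;d\phi(\Xi)+\frac12\int\Box\phi\,\big(|\nabla_xv|^2-|\nabla_yv|^2\big).$$

Take $\phi=\Theta(\rho)$ with $\Theta'=w/\rho$. Then $\Theta''\ge(s-1)w/\rho^2$. Since $|\nabla_x\rho|=|\nabla_y\rho|=1$, we have $\Box\phi=\Theta'\,\Box\rho$, with no term containing $\Theta''$. Hence
$$\int\frac{(s-1)w}{\rho^2}\,d\rho(\Xi)^2+\int\frac w\rho\,\nabla^2\rho(\Xi,\Xi)\le\int\frac w\rho\,|\Box v|\,|d\rho(\Xi)|+\frac12\int\frac w\rho\,|\Box\rho|\,|\nabla v|^2.$$
By Cauchy–Schwarz and (3.3),
$$\int\kappa w|\nabla^\perp v|^2\le C\int w|\Box v|^2+Ck^{-1}\int\kappa w|\nabla v|^2.\tag{3.4}$$

**Step 3: radial derivatives.** Fix $y$, and integrate in $x$ only. Write $\partial_\rho v=\langle\nabla_x\rho,\nabla_xv\rangle$ and $\Psi(\rho)=\int_0^\rho w$. Since $\vartheta$ is nondecreasing, $\Psi\le\rho w/(s+1)$. Multiplying $\Delta_xv$ by $\Psi\,\partial_\rho v$ gives the Rellich identity
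$$\int(w-\Psi\Delta_x\rho)(\partial_\rho v)^2=\int(w+\Psi\Delta_x\rho)|\nabla_x^\perp v|^2-2\int\Psi\,\nabla_x^2\rho(\nabla_xv,\nabla_xv)-2\int\Psi\,\Delta_xv\,\partial_\rho v.$$
Here $\nabla_x^2\rho\ge0$. Because $s+1>n-1$, (3.3) gives $w-\Psi\Delta_x\rho\ge cw$ for large $k$. Thus
$$\int w(\partial_\rho v)^2\le C\int w\big(|\nabla_x^\perp v|^2+\rho^2|\Delta_xv|^2\big).$$

Integrating $\operatorname{div}_x(\rho^{-1}wv^2\nabla_x\rho)$ and using $\Delta_x\rho\ge0$ gives the Hardy inequality
$$\int w\rho^{-2}v^2\le4(s-1)^{-2}\int w(\partial_\rho v)^2.$$

Multiply these two bounds by $\kappa$ and integrate in $y$. Do the same with $x$ and $y$ exchanged, using the comparable factor $ke^{-2k\omega(x)}$. Combine the results with (3.4), use $\kappa\rho^2\le1$, and absorb the term containing $k^{-1}$. This yields
$$\int\kappa w\big(|\nabla v|^2+\rho^{-2}v^2\big)\le C\int w\big(|\Delta_xv|^2+|\Delta_yv|^2\big).\tag{3.5}$$
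Taking real and imaginary parts extends this to complex $v$.

**Step 4: return to $g$.** For $f=k\omega$ we have
$$\Delta_{g_k}\big(e^{-(n-2)f/2}v\big)=e^{-(n+2)f/2}\big(\Delta_gv+O(k^2)v\big).$$
Apply (3.5) to $e^{-(n-2)(f(x)+f(y))/2}v$. Up to bounded factors, the powers of $e^f$ cancel on both sides. Using (3.2) and $d^{-2}\ge k^6$, we obtain in the metric $g\oplus g$
$$k\int w\big(|\nabla v|^2+d^{-2}|v|^2\big)\le C\int w\big(|\Delta_xv|^2+|\Delta_yv|^2+k^4|v|^2\big).$$
For large $k$, the left side absorbs $k^4|v|^2$ and the bounded lower-order terms of $P^t$ and $Q$. Finally, let $\vartheta$ increase to $\mathbb 1_{(t,\infty)}$. ∎

### 3.2 Obtaining a growth bound for $K$

Fix $s=n+2m-\frac52$, which satisfies $s>\max(1,n-2)$. By (1.2), $d^s|R_yG(y,x)|^2$ is bounded by $d^{1-n}$ times an integrable function of $y$. Hence
$$\int_{U\times U}d^s|R_yG(y,x)|^2<\infty.\tag{3.6}$$

**Lemma 3.2.** *There are a neighborhood $B_2\subset B_1$ of $0$ and a sequence $t_j\to0$ such that*
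$$\int_{\{y\in B_2,\ t_j<d<2t_j\}}|K|^2\le Ct_j^{7/4-s}.$$

*Proof.* Fix a small $t_0>0$. For $\sigma\ge\sigma_0$ and $t>0$ put
$$\mathcal E(\sigma,t)=1+\int_{\{y\in B_1,\ \omega(y)>\sigma,\ t<d<t_0\}}\big(|K|^2+|\nabla K|^2\big).$$
This is finite by Proposition 2.5. Let $\zeta$ be a smooth function equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$.

We apply (3.1) to $v=\zeta(k^3d)K$ with $t=2k^{-3}e^{k\sigma}$. Suppose $d<k^{-3}$ and $\rho_k>t$. Then (3.2) shows that $\omega(y)>\sigma$ and that $d$ is bounded below. Also $K=0$ for $y\notin\Gamma$, and $\Gamma\cap B_1\cap\{\omega\ge\sigma_0\}$ is compact. So we can cut off $v$ near the diagonal and near $\partial B_1$ without changing it on $\{\rho_k>t\}$. This justifies the application.

On the support of $K$ we have $\omega(y)\le\omega_0$. The commutators with $\zeta(k^3d)$ are bounded by $Ck^6(|K|+|\nabla K|)$ and are supported in $k^{-3}/2\le d<k^{-3}$. Using (2.1), (3.2) and (3.6), we get
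$$\int_{\mathcal R}e^{ks\omega(y)}d^s\big(|\nabla K|^2+d^{-2}|K|^2\big)\le Ck^{12}e^{ks\omega_0}\,\mathcal E(\sigma,k^{-3}/2),\tag{3.7}$$
where
$$\mathcal R=\{y\in B_1,\ 4k^{-3}e^{-k(\omega(y)-\sigma)}<d<k^{-3}/2\}.$$
On $\mathcal R$ we have $e^{k\omega(y)}d\ge k^{-3}$. Therefore, for $\sigma'>\sigma$ and large $k$,
$$\mathcal E\big(\sigma',4k^{-3}e^{-k(\sigma'-\sigma)}\big)\le e^{Ck}\,\mathcal E(\sigma,k^{-3}/2).\tag{3.8}$$

Put $\eta=(\omega_0-\sigma_0)/4$ and $\sigma_1=\sigma_0$. Define
$$k_{j+1}=k_j^2,\qquad\sigma_{j+1}=\sigma_j+k_j^{-1/2}.$$
If $k_1$ is large, then for all $j$ we have $\sigma_j\le\omega_0-2\eta$ and $4k_j^{-3}e^{-\sqrt{k_j}}\le k_{j+1}^{-3}/2$. Iterating (3.8) gives
$$\mathcal E(\sigma_j,k_j^{-3}/2)\le C'e^{C(k_1+\dots+k_{j-1})}\le C'e^{2C\sqrt{k_j}}.$$

Let $t_j=e^{-\eta k_j}$ and $B_2=B_1\cap\{\omega>\omega_0-\eta/(8s)\}$. For large $j$, the region in the statement lies in $\mathcal R$ with $(k,\sigma)=(k_j,\sigma_j)$. So (3.7) gives
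$$t_j^{s-2}\int_{\{y\in B_2,\ t_j<d<2t_j\}}|K|^2\le C''k_j^{12}e^{\eta k_j/8+2C\sqrt{k_j}}\le C'''t_j^{-1/4}.\qquad∎$$

### 3.3 Proof of Theorem 2.1

Shrink $B_2$ to a small ball about $0$ on which the frame is defined. Let $\chi\in C_c^\infty(D^{\rm int})$ equal $1$ near $\overline{B_2}$. For $u\in\mathcal H$ we claim that
$$\mathcal A_Ru(y)=\int K(x,y)\,P(\chi u)(x)\,dx,\qquad y\in B_2.\tag{3.9}$$
The function $P(\chi u)=[P,\chi]u$ vanishes near $\overline{B_2}$. By (2.1), applying $Q$ to the right side gives $RGP(\chi u)=Ru$. Applying $Q$ to the left side also gives $Ru$. Both sides vanish on $B_2\setminus\Gamma$, so (3.9) follows by unique continuation.

For almost every $y$, the function $K(\cdot,y)$ solves $P^tK=0$ away from $y$. So in (3.9) we may replace $\chi$ by a cutoff $\chi_t$ that equals $1$ for $d\le t$ and $0$ for $d\ge2t$, with $|\nabla^j\chi_t|\le Ct^{-j}$ for $j\le2$.

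Put $u^y=u-\sum_i(c_iu)(y)u_i$. By (1.3), $|u^y|\le Cd^m$ and $|\nabla u^y|\le Cd^{m-1}$. Hence $|[P,\chi_t]u^y|\le Ct^{m-2}$. By Cauchy–Schwarz and Lemma 3.2,
$$\Big\|\mathcal A_Ru-\sum_i(c_iu)\mathcal A_Ru_i\Big\|_{L^2(B_2)}^2\le Ct_j^{2m-4+n}\,t_j^{7/4-s}=Ct_j^{1/4}.$$
Letting $j\to\infty$ completes the proof. ∎

## 4 Global recovery

**Theorem 4.1.** *Let $R$ be a differential operator of order at most $m$ with coefficients in $L^2(M)$, extended by zero to $\tilde M$. Suppose that*
$$\int_M(Ru)v=0\qquad\text{for all }u\in\mathcal S(P),\ v\in\mathcal S(Q^t).$$
*Then there is a differential operator $A$ on $N$ of order at most $m-1$, with $H^2_{\rm loc}$ coefficients vanishing on $O\cap N$, such that $Au=\mathcal A_Ru$ for $u\in\mathcal H$. Moreover, $QAu=Ru$ for every solution of $Pu=0$ on an open subset of $N$.*

*Proof.* If $\psi\in C_c^\infty(O\cap N)$, then $G_Q^t\psi$ restricts to an element of $\mathcal S(Q^t)$. So the hypothesis gives $\mathcal A_Ru=0$ on $O\cap N$ for all $u\in\mathcal H$.

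Say that $A$ *represents* $\mathcal A_R$ on an open set if $A$ has order at most $m-1$, has $H^2_{\rm loc}$ coefficients, and satisfies $Au=\mathcal A_Ru$ there for all $u\in\mathcal H$. Let $\mathcal G\subset N$ be the open set of points near which such an $A$ exists. It contains $O\cap N$.

Given a frame of order $m-1$ at a point of $N\setminus E$, consider the operator
$$\sum_i(\mathcal A_Ru_i)\,c_i.\tag{4.1}$$
Its coefficients lie in $H^2_{\rm loc}$ by Lemma A.2. By (1.3), it represents $\mathcal A_R$ on the part of its domain that lies in $\mathcal G$.

Suppose that the component $\mathcal G'$ of $\mathcal G$ containing $E$ is not all of $N$. Then there are a point $y_0\in N\setminus\mathcal G$ and an open coordinate ball $B$ with $y_0\in\partial B$ and $\overline B\subset\mathcal G'\cup\{y_0\}$. Join $E$ to $B$ by a path in $\mathcal G'$. Let $\Omega$ be the union of $B$ with a thin connected neighborhood of $E$ and of this path.

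We patch local representatives by a partition of unity, using (4.1) near $y_0$ and $0$ near $E$. This gives an operator $A_0$ that represents $\mathcal A_R$ on $\Omega$ and whose coefficients lie in $H^2$ and have compact support in $N\setminus E$.

The operator $R'=R-(QA_0-A_0P)$ has order at most $m$ and $L^2$ coefficients, because $P$ and $Q$ have the same principal part. For $u\in\mathcal H$ we have $A_0Pu=0$, so
$$\mathcal A_{R'}u=\mathcal A_Ru-A_0u.$$
This vanishes on $\Omega$, and therefore so does $R'u=Q\mathcal A_{R'}u$. We may thus set the coefficients of $R'$ to zero on $\Omega$ without changing $\mathcal A_{R'}$. Theorem 2.1, applied to $R'$, shows that $y_0\in\mathcal G$. This is a contradiction.

Hence $\mathcal G=N$. Patching the operators (4.1) gives $A$, with coefficients vanishing on $O\cap N$. The operator $R-(QA-AP)$ has order at most $m$ and annihilates $\mathcal H$ on $N\setminus E$. Using frames of order $m$, we see that it annihilates all local solutions. ∎

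### 4.1 Proofs of Theorems 1.1 and 1.2

When $m=1$, the operator $A$ is multiplication by a function $a$. Every $1$-jet is the jet of a solution by Lemma A.2, so $R=Qa-aP$. If $b_P,b_Q$ are the first-order parts of $P,Q$, then the first-order part of $Qa-aP$ is
$$-2\nabla a+a(b_Q-b_P).\tag{4.2}$$

We will also use the following fact. An $H^1_{\rm loc}$ function on $N$ with $|\nabla a|\le C|a|$ is locally Lipschitz, by repeated Sobolev embedding. By Gronwall's inequality it then vanishes everywhere or nowhere.

*Proof of Theorem 1.1.* Let $q\in L^2(M)$. Apply Theorem 4.1 with $P=P_1$, $Q=P_2^t$, $R=q$ and $m=1$. Then (4.2) is zero, and $a=0$ on $O\cap N$. Hence $a=0$, and so $q=0$.

Now let $P,Q$ have smooth coefficients and let $q$ be a compactly supported distribution in $M^{\rm int}$. It suffices to show that $q$ is smooth.

We first improve the coefficients at the cost of raising the order. Consider a term $r\partial^\alpha$ with $r\in H^\sigma$ compactly supported in an interior chart. A parametrix gives a compactly supported $a\in H^{\sigma+2}$ with $\Delta_ga+r$ smooth. Then $r\partial^\alpha-(Qa\partial^\alpha-a\partial^\alpha P)$ has coefficients in $H^{\sigma+1}$.

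After finitely many such steps we obtain an operator $A_0$, with compactly supported distribution coefficients, such that $R=q-(QA_0-A_0P)$ has $L^2$ coefficients. This $R$ satisfies the hypothesis of Theorem 4.1. With $A_1=A+A_0$ we get $QA_1u=qu$ for all local solutions $u$.

We now show by induction on the order $l$ of $A_1$ that $q$ is smooth whenever $QA_1-A_1P-q$ agrees on local solutions with an operator having smooth coefficients. If $A_1=0$, apply this identity to a non-vanishing local solution.

Otherwise, subtract from $A_1$ an operator of the form $BP$ so that its principal symbol $a_l$ becomes a trace-free symmetric tensor. The part of $QA_1-A_1P$ of order $l+1$ is
$$-2\operatorname{sym}\nabla a_l+\operatorname{sym}\big((b_Q-b_P)\otimes a_l\big).$$
By Lemma A.2, every $(l+1)$-jet with zero $l$-jet and trace-free top part is the jet of a solution. Evaluating the identity on smooth families of such jets shows that the trace-free part of this tensor is smooth.

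The resulting first-order system for $a_l$ has injective symbol. Indeed, for real $\eta\neq0$ the polynomials $\langle\eta,\xi\rangle$ and $|\xi|^2$ are coprime, and no non-zero harmonic polynomial is divisible by $|\xi|^2$. Hence $a_l$ is smooth. Subtracting an operator with smooth coefficients lowers the order of $A_1$, which completes the induction. ∎

*Proof of Theorem 1.2.* If $c$ is as stated, then $u\mapsto cu$ preserves the Cauchy data.

Conversely, suppose that $\mathcal C(P_1)=\mathcal C(P_2)$. Given $u\in\mathcal S(P_1)$, choose a solution $\tilde u$ of $P_2\tilde u=0$ with the same data. Then $w=\tilde u-u$ satisfies
$$P_2w=(P_1-P_2)u,\qquad w|_{\partial M}=0,\qquad\partial_\nu w|_\Sigma=0.$$
Green's formula gives $\int_M((P_1-P_2)u)\,v=0$ for all $v\in\mathcal S(P_2^t)$.

Apply Theorem 4.1 with $P=P_1$, $Q=P_2$ and $R=\mathbb 1_M(P_1-P_2)$, and put $c=1+a$. In $M^{\rm int}$ we get
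$$P_2c=cP_1,\qquad2\nabla c=c(b_2-b_1),$$
while $c=1$ on $O\cap N$. Thus $c$ vanishes nowhere, belongs to $C^{1,1}(M)$, and satisfies $c=1$ and $\nabla c=0$ on $\Sigma'$.

The first-order equation and one initial value determine $c$. So $c$ does not change when $\Sigma'$ is enlarged, and the boundary conditions hold on all of $\Sigma$. If $b_1=b_2$, then $c=1$. ∎

### 4.2 Proof of Theorem 1.3

If $\dot g=\mathcal L_Zg$ and $u_1,u_2$ are harmonic, then
$$\gamma(\nabla u_1,\nabla u_2)=\operatorname{div}\big((Zu_1)\nabla u_2+(Zu_2)\nabla u_1-\langle\nabla u_1,\nabla u_2\rangle Z\big).$$
The divergence theorem proves the "if" part.

For the converse, choose a smooth $Z_0$ with $Z_0=0$ and $\nabla_\nu Z_0=\gamma(\nu,\cdot)^\sharp$ on $\partial M$. After subtracting $\mathcal L_{Z_0}g$ from $\dot g$, we may assume that $\gamma(\nu,\cdot)=0$ on $\partial M$. Integration by parts then shows that Theorem 4.1 applies with $P=Q=-\Delta_g$, $m=2$ and $R=-\operatorname{div}(\gamma\nabla\,\cdot\,)$.

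Write $A=Z+a$, where $Z$ is a vector field. Taking $u=1$ gives $\Delta_ga=0$ on $N$, so $a=0$ by unique continuation. For local harmonic functions $u$ in $M^{\rm int}$ we therefore have
$$\operatorname{div}(\gamma\nabla u)=\Delta_g(Zu)=\langle\mathcal L_Zg,\nabla^2u\rangle+\langle\Delta Z+\operatorname{Ric}Z,\nabla u\rangle,$$
where $\Delta Z=\nabla^i\nabla_iZ$. The gradient and the trace-free Hessian of $u$ at a point are arbitrary. Hence, for some function $h$,
$$\gamma=\mathcal L_Zg-hg,\qquad\operatorname{div}\gamma=\Delta Z+\operatorname{Ric}Z.$$

Since $\operatorname{div}\mathcal L_Zg=\Delta Z+\operatorname{Ric}Z+\nabla\operatorname{div}Z$, the function $h-\operatorname{div}Z$ is constant. On $\Sigma'$ the traces of $Z$ and $\nabla Z$ vanish, and $\gamma(\nu,\nu)=0$. So the constant is zero. As $n\ne2$, it follows that $\dot g=\mathcal L_Zg$.

This equation expresses $\nabla^2Z$ linearly in terms of $Z$ and $\nabla\dot g$. Thus $(Z,\nabla Z)$ solves a linear ODE with smooth coefficients along every curve. Consequently $Z$ is smooth up to $\partial M$ and does not change when $\Sigma'$ is enlarged. In particular, $Z=0$ on $\Sigma$.

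Finally, the Dirichlet Laplacian is invertible, so $G$ is its ordinary Green's operator. Take $u=G\varphi\in\mathcal H$ with $\varphi\ge0$ and $\varphi\ne0$. On $\partial M\setminus\Sigma$ we have $u=0$ and $Zu=\mathcal A_Ru=0$, while $\partial_\nu u\ne0$ by Hopf's lemma. So $Z$ is tangent to the boundary there. ∎

## Appendix A. Green's operators and jets of solutions

**Lemma A.1.** *There is a finite-rank operator $F$ with smooth kernel supported in $E_0^{\rm int}\times E_0^{\rm int}$ such that $P+F:H^2\cap H^1_0(\tilde M)\to L^2(\tilde M)$ is bijective. Its inverse $G$ satisfies (1.2).*

*Proof.* The Dirichlet realization of $P$ is Fredholm of index zero. Let $(e_i)$ and $(e_i')$ be bases of the kernels of $P$ and $P^t$. By unique continuation, each basis remains linearly independent on $E_0$. So there are $\alpha_i,\alpha_i'\in C_c^\infty(E_0^{\rm int})$ with $\int e_i\alpha_j=\int e_i'\alpha_j'=\delta_{ij}$.

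Put $Fu=\sum_i(\int u\alpha_i)\alpha_i'$. If $(P+F)u=0$, then pairing with $e_j'$ gives $\int u\alpha_j=0$ for every $j$. Thus $Pu=0$, and then $u=0$. Hence $P+F$ is bijective. The same construction gives $G_Q$.

Let $p=4n/3$. By elliptic regularity, $G$ maps $W^{m-1,p}$ into $W^{m+1,p}\subset C^{m,1/4}$. For $|\alpha|\le m$, the functionals $\partial_y^\alpha G(y,\cdot)$ are therefore bounded on $W^{m-1,p}$, uniformly and continuously in $y$. They are annihilated by $P^t$ on $N\setminus\{y\}$. Interior estimates on a ball about $x$ of radius comparable to $d$ bound their value at $x$ by $Cd^{-(m-1)-n+n/p}$. This is (1.2). ∎

The next lemma is a standard duality argument; compare [Ma, LLS, OA1].

**Lemma A.2.** *Let $y\in N\setminus E$. Suppose that $l\le1$, or that $P$ has smooth coefficients. The $l$-jets at $y$ of elements of $\mathcal H$ are exactly the jets satisfying $\partial^\alpha Pu(y)=0$ for $|\alpha|\le l-2$. Frames of order $l$ exist. The $c_i$ have smooth coefficients if $P$ does, and have coefficients in $W^{2,p}$ for all $p<\infty$ if $l=0$.*

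*Proof.* Let $\mu$ be a distribution of order at most $l$, supported at $y$, that annihilates $\mathcal H$. Then $w=G^t\mu$ vanishes on $E^{\rm int}$ and satisfies $P^tw=\mu$ on $N$. By unique continuation, $w|_N$ is supported at $y$.

If $l\le1$, then $w\in L^{p'}$ for $p>n$, so $w|_N=0$ and $\mu=0$. If $P$ has smooth coefficients, then $P^t$ raises the order of a non-zero distribution supported at $y$ by exactly two. So $w$ has order at most $l-2$. This identifies the space of jets and shows that its dimension does not depend on $y$.

Choose $u_i\in\mathcal H$ whose jets form a basis of this space at $y$. They also form a basis at nearby points. The coordinates with respect to this basis define the operators $c_i$. For $l=0$, the single operator is multiplication by $1/u_1$. ∎
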